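\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nd}{\noindent}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Qb}{\overline{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\wC}{\widetilde{C}}
\newcommand{\wX}{\widetilde{X}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\CH}{CH}
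\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title{Projective varieties without toric degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite SAGBI or Khovanskii basis of a homogeneous coordinate ring yields a flat degeneration of a projective variety to an irreducible toric variety. It is a basic question whether every projective variety has such a degeneration, when both the embedding and the family may be chosen freely.

We show that the answer is negative in characteristic zero in every dimension at least two, and affirmative in positive characteristic. The main counterexample is a surface with normal crossings and ample canonical sheaf, obtained by adapting a gluing construction of Kuroda. We also give a normal counterexample with one singular point, and smooth surfaces with no isotrivial toric degeneration.
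\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field. Varieties are irreducible and reduced. A {\it toric variety} is a variety on which a torus acts with a dense orbit; it need not be normal. Let $V$ be a projective variety of dimension $n$ over $k$. A {\it toric degeneration} of $V$ is a flat projective morphism $\cX\to B$ to a variety $B$ such that one closed fiber is isomorphic to $V$ and some closed fiber is a toric variety. No polarization of $V$ is prescribed. The degeneration is {\it isotrivial} if $B$ is a smooth curve and the geometric generic fiber is isomorphic to the base change of $V$.

The usual sources of toric degenerations are SAGBI bases \cite{RS} (see also \cite{BC}) and, more generally, Khovanskii bases \cite{KM}. Let $L$ be an ample line bundle on $V$ with a nonzero rational section $s_0$, and let $v$ be a valuation of $k(V)/k$ with value group $\Z^n$. Consider the monoid
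$$
\Gamma(L,v):=\{(j,v(s/s_0^j))\mid j\ge0,\ 0\ne s\in H^0(V,L^j)\}.
$$
If it is finitely generated, then a theorem of Anderson \cite{Anderson} gives a polarized flat projective family over the affine line whose fiber over $0$ is the toric variety $\Proj k[\Gamma(L,v)]$, and which is the constant family $(V,L^m)$ elsewhere, for some $m\ge1$. This leads to the question which lies behind \cite{AKL} and \cite{KMM}:

\smallskip
\centerline{\it Does every projective variety have a toric degeneration?}
\smallskip

Several results come close to an affirmative answer. Anderson--K\"uronya--Lozovanu \cite{AKL} found flags for which the closed cone over $\Gamma(L,v)$ is rational and simplicial. Kaveh--Manon--Murata \cite{KMM} proved that every $V$ degenerates to a variety with a faithful action of a torus of dimension $n-1$. Chiriv\`i--Fang--Littelmann \cite{CFL} degenerated varieties which are smooth in codimension one to reduced unions of toric varieties. In the other direction, Ilten--Wrobel \cite{IW} showed that, for a {\it fixed} $L$ on a curve, there may be no $v$ with $\Gamma(L,v)$ finitely generated. Their obstruction is that no point of the curve is proportional to $L$ modulo torsion. It disappears when $L$ is changed. To our knowledge, no variety without a toric degeneration has been known.

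In this paper, we prove that the answer in dimension $n$ is affirmative if and only if $n\le 1$ or $k$ has positive characteristic (Theorems~\ref{thm:main} and \ref{thm:positive}). Our counterexamples do not even lie in an irreducible family with a unirational variety. Thus the dimension $n-1$ of the torus in \cite{KMM} cannot be raised, whatever family is used. In dimension seven we obtain a normal counterexample (Theorem~\ref{thm:normal}). For smooth varieties we settle the isotrivial version: a very general surface of degree at least seven in $\PP^3_\C$ has no isotrivial toric degeneration (Theorem~\ref{thm:smooth}). Whether every smooth variety of characteristic zero has a possibly non-isotrivial one remains open.

The construction comes from Kuroda \cite{Kuroda}. He places copies of one ring on several faces of a cone, requires the components on these faces to correspond to each other, and imposes no condition off the faces. The resulting algebra is finitely generated, but the identification rules out a finite SAGBI basis for all monomial orders at once. We glue in the same way, with four disjoint copies of a curve $C$ on a surface in the role of the faces. The identifications have two effects. They prevent $C$ from deforming, and they force all polarizations to determine the same $\Q$-divisor class $\theta$ of degree one on $C$. A toric fiber would make $\theta$ the class of a point, and we choose $C$ so that it is not. This last step extends the obstruction of \cite{IW} to higher dimensions and arbitrary families. We also borrow the use of Galois closures of Belyi maps to produce rigid objects, as in \cite{BCG}. For other effects of gluing curves on the line bundles of a surface, see \cite{Kollar}.

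Section~\ref{sect:main} contains the construction and the main theorem. Section~\ref{sect:prel} provides the curve $C$ and a specialization lemma, and Section~\ref{sect:proof} proves the main theorem. The normal and the smooth examples, and the case of positive characteristic, are treated in Section~\ref{sect:ex}.

\medskip

\nd{\bf Notation}\quad Except in Theorem~\ref{thm:positive}, $k$ has characteristic zero, and we fix an embedding $\Qb\subset k$. The letter $\Omega$ denotes an algebraically closed extension of $k$. We write $\Pic(V)_\Q$ for $\Pic(V)\otimes\Q$, and $T_V$ for the sheaf of derivations of $\cO_V$. The Legendre elliptic curve $y^2=x(x-1)(x-\lambda)$ is denoted by $E_\lambda$.

\section{Construction and main result}\label{sect:main}

We first record the form of \cite[Lem.~2.1]{Kuroda} that we need. Let $S$ be a Noetherian ring, and let $\sB$ and $R$ be nonnegatively graded $S$-algebras, where $\sB$ is finitely generated and $\sB_0=S$. Let $r_1,\ldots,r_4:\sB\to R$ be graded homomorphisms such that $(r_1,\ldots,r_4):\sB_m\to R_m^{4}$ is surjective for $m\gg0$. For graded automorphisms $\gamma_1,\gamma_2$ of $R$, put
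\begin{equation}\label{eq:A}
\sA:=\{f\in\sB\mid r_2(f)=\gamma_1r_1(f),\ r_4(f)=\gamma_2r_3(f)\}.
\end{equation}
This algebra contains the ideal $J:=\bigcap_i\ker r_i$ of $\sB$.

\begin{lem}\label{lem:glue}
$\sB$ is a finite $\sA$-module, and $\sA$ is a finitely generated $S$-algebra.
\end{lem}
\begin{proof}
Let $f\in\sB_m$ with $m\gg0$. For each $i$ there is $a_i\in\sA_m$ with $r_i(a_i)=r_i(f)$. Then $(f-a_1)\cdots(f-a_4)\in J\subset\sA$, so $f$ is integral over $\sA$. Passing to powers, we see that every homogeneous element is integral over $\sA$. Now apply \cite[Prop.~7.8]{AM}.
\end{proof}

Our surface depends on four pieces of data. We show in Proposition~\ref{prop:data} that they exist over $\Qb$.

\smallskip

\nd (A1) A smooth projective curve $C$ of genus $g\ge4$, with automorphisms $\sigma_1,\sigma_2$ generating a group $G$ such that $C/G\cong\PP^1$ and $\beta:C\to C/G$ has three branch points.

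\smallskip

Put $\theta:=|G|^{-1}\beta^*\cO(1)\in\Pic(C)_\Q$. Since $\sum_{\sigma\in G}\sigma^*=\beta^*\beta_*$, we have
\begin{equation}\label{eq:inv}
\Pic(C_\Omega)_\Q^{\,G}=\Q\theta\quad\text{for every }\Omega.
\end{equation}

\nd (A2) For every $\Omega$, no point of $C(\Omega)$ has class $\theta$ in $\Pic(C_\Omega)_\Q$.

\smallskip

\nd (A3) A line bundle $\tau$ of order two on $C$ with $\sigma_i^*\tau\not\cong\tau$ for $i=1,2$. We denote by $\wC\to C$ the corresponding \'etale double cover, and by $\iota$ its involution.

\smallskip

\nd (A4) An element $\lambda_0\in k\setminus\{0,1\}$ with $\Hom(\Jac\wC,E_{\lambda_0})=0$.

\smallskip

Let $S$ be a field containing $k$ or the ring $k[[t]]$, and let $\lambda\in S$ be such that $\lambda(\lambda-1)$ is a unit. The involution $(\iota,-1)$ acts freely on $\wC\times E_\lambda$. Let $Y_\lambda$ be the quotient, with its two projections
$$
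\pi:Y_\lambda\to C_S\quad\text{and}\quad\varpi:Y_\lambda\to E_\lambda/\{\pm1\}=\PP^1_S.
$$
The four $2$-torsion points of $E_\lambda$ give disjoint sections $Z_1,\ldots,Z_4$ of $\pi$, which we identify with $C_S$. Put $Z:=\bigsqcup Z_i$. Each $Z_i$ has normal bundle $\tau$, since $-1$ acts by $-1$ on the tangent line at a $2$-torsion point. The line bundle $F:=\varpi^*\cO(1)$ is trivial on each $Z_i$, and we fix trivializations. Since $(\pi,\varpi)$ is finite, $H:=\pi^*\omega_C\otimes F$ is ample. We take
$$
\sB:=\bigoplus_{m\ge0}H^0(Y_\lambda,H^m),\qquad R:=\bigoplus_{m\ge0}H^0(C_S,\omega_C^m),\qquad\gamma_i:=\sigma_i^*,
$$
and let $r_i$ be the restriction to $Z_i$. By Serre vanishing, Lemma~\ref{lem:glue} applies. We define $X_\lambda:=\Proj\sA$, and denote by $\nu:Y_\lambda\to X_\lambda$ the induced finite morphism.

\begin{thm}\label{thm:basic}
$X_\lambda$ is flat and projective over $S$, and its formation commutes with passage to geometric fibers. If $S$ is an algebraically closed field, then $X_\lambda$ is a surface with normal crossings and ample canonical sheaf. It is obtained from its normalization $Y_\lambda$ by identifying $c\in Z_2$ with $\sigma_1(c)\in Z_1$, and $c\in Z_4$ with $\sigma_2(c)\in Z_3$.
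\end{thm}
\begin{proof}
The homomorphism $(r_2,r_4):\sA\to R\times R$ is surjective in large degrees, so it defines a closed subscheme $D\cong C_S\sqcup C_S$ of $X_\lambda$. The map $(r_2-\gamma_1r_1,\ r_4-\gamma_2r_3):\sB\to R\times R$ is $\sA$-linear with kernel $\sA$, and is surjective in large degrees. Hence
$$
0\to\cO_{X_\lambda}\to\nu_*\cO_{Y_\lambda}\to\cO_D\to0
$$
is exact. The last two terms are flat over $S$, which gives the first assertion. Over an algebraically closed field, this sequence describes the stated identification, and shows that the complete local rings along $D$ have the form $S[[u,x,y]]/(xy)$. Finally, $\nu^*\omega_{X_\lambda}=\omega_{Y_\lambda}(Z)$ has the ample class $\pi^*\omega_C+2F$ in $\Pic(Y_\lambda)_\Q$.
\end{proof}

We write $X:=X_{\lambda_0}$ and $Y:=Y_{\lambda_0}$. We can now state our main result.

\begin{thm}\label{thm:main}
Let $n\ge2$, and let $W$ be a product of $n-2$ smooth projective curves of genus at least two. If $X\times W$ is a closed fiber of a flat projective morphism to a variety, then no closed fiber of this morphism is a unirational variety. In particular, $X\times W$ has no toric degeneration.
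\end{thm}

Together with Anderson's theorem, this gives the following.

\begin{cor}
On $X\times W$, the monoid $\Gamma(L,v)$ is not finitely generated for any ample line bundle $L$ and any valuation $v$ with value group $\Z^n$.
\end{cor}

\section{Preliminary}\label{sect:prel}

\begin{prop}\label{prop:data}
There exist data {\rm (A1)--(A4)} defined over $\Qb$.
\end{prop}
\begin{proof}
Consider the smooth projective curves $C^\circ:y^2=x^6+1$ and $E^\circ:y^2=x^3+1$, of genus two and one, and the double covers
$$
\alpha_1(x,y):=(x^2,y),\qquad\alpha_2(x,y):=(x^{-2},yx^{-3})
$$
from $C^\circ$ to $E^\circ$. Let $\hat h$ be the canonical height on $E^\circ(\Qb)$, normalized to differ from the Weil height of the first coordinate by a bounded function \cite[VIII.9]{Silverman}. Since $x^2$ and $x^{-2}$ have the same Weil height, there is a constant $c$ with
\begin{equation}\label{eq:height}
|\hat h(\alpha_1(z))-\hat h(\alpha_2(z))|\le c\quad\text{for all }z\in C^\circ(\Qb).
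\end{equation}
Fix $Q\in E^\circ(\Qb)$ with $\hat h(Q)>c$. Let $f:C^\circ\to\PP^1$ be the composite of $\alpha_1$ and a double cover $E^\circ\to\PP^1$ ramified at $Q$. Then $f^*\cO(1)=2\alpha_1^*[Q]$.

By Belyi's theorem \cite{Belyi}, there is a nonconstant $b:\PP^1\to\PP^1$ over $\Qb$ such that $b\circ f$ is unramified outside $\{0,1,\infty\}$. Composing $b$ with $x\mapsto x^m$, we may assume that $\deg(b\circ f)>168$. Let $\beta:C\to\PP^1$ be the Galois closure of $b\circ f$, with group $G$, and let $\mu:C\to C^\circ$ be the projection. Then $g\ge2$, and Hurwitz's bound $|G|\le84(g-1)$ gives $g\ge4$. The group $G$ is generated by three inertia generators with product one, whose orders $e_i$ satisfy $\sum 1/e_i<1$. So two of them have order at least three. We take these as $\sigma_1,\sigma_2$. This proves (A1).

Suppose that $z\in C(\Omega)$ has class $\theta$. Applying $\mu_*$ and comparing degrees, we see that $z^\circ:=\mu(z)$ has class $\frac12\alpha_1^*[Q]$. We push this relation forward by $\alpha_1$ and $\alpha_2$, and take sums in $E^\circ$. The involution of $\alpha_1$ changes $\alpha_2$ into $-\alpha_2$, so we find that $\alpha_1(z^\circ)-Q$ and $\alpha_2(z^\circ)$ are torsion points. Hence $z^\circ\in C^\circ(\Qb)$, $\hat h(\alpha_1(z^\circ))=\hat h(Q)$ and $\hat h(\alpha_2(z^\circ))=0$. This contradicts (\ref{eq:height}), proving (A2).

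The group $G$ acts faithfully on $H^1(C(\C),\Z)$. By Minkowski's lemma, an integer matrix of finite order which is congruent to the identity modulo $2$ has order at most two. Hence each $\sigma_i$ fixes only a proper subgroup of $\Pic(C)[2]$. No group is the union of two proper subgroups, so $\tau$ exists as in (A3).

Finally, $\Jac\wC$ has elliptic quotients in only finitely many isogeny classes. There are infinitely many isogeny classes over $\Qb$, as the curves with complex multiplication show. This gives (A4).
\end{proof}

Let $\kappa$ be an algebraically closed field, $K:=\kappa((t))$, and $T$ a smooth projective variety over $\kappa$. There is a specialization homomorphism $\spe:\CH_0(T_K)\to\CH_0(T)$ which sends a $K$-point to its reduction \cite[\S20.3]{Fulton}. It sends the base change of a class on $T$ to the same class.

\begin{lem}\label{lem:sp}
Let $\cX\subset\PP^N_{\kappa[[t]]}$ be a flat closed subscheme whose special fiber $X_0$ is a unirational variety of dimension $n$ and degree $d$. Let $\nu:\widetilde V\to\cX_K$ be a birational morphism of projective varieties, and let $\rho:\widetilde V\to T_K$ be a morphism. Then there is $z\in T(\kappa)$ such that
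$$
\spe\bigl(\rho_*(c_1(\nu^*\cO(1))^n)\bigr)=d\,[z].
$$
\end{lem}
\begin{proof}
The scheme $\cX$ is integral by flatness. Its local ring at the generic point $\xi$ of $X_0$ is a discrete valuation ring with uniformizer $t$. By the valuative criterion, $\rho\circ\nu^{-1}$ extends to a morphism $\psi:U\to T_{\kappa[[t]]}$ on an open neighborhood $U$ of $\xi$. We may assume that $U$ is smooth over $\kappa[[t]]$ and that $\nu$ is an isomorphism over $U_K$.

Take a dominant morphism from an open subset of a projective space to $U\cap X_0$. Any two points of this open subset lie on a line, so their images in $T$ are rationally equivalent. After shrinking $U$, the points $\psi(x)$ with $x\in(U\cap X_0)(\kappa)$ therefore have one and the same class $[z]$.

A general linear subspace $\Lambda\subset\PP^N_\kappa$ of codimension $n$ meets $X_0$ transversally in $d$ points of $U$. The scheme $\cX\cap\Lambda_{\kappa[[t]]}$ is proper over $\kappa[[t]]$, so it is contained in $U$, and it is \'etale by the Jacobian criterion. By Hensel's lemma it is a disjoint union of $d$ sections. The inverse images of their generic points represent $c_1(\nu^*\cO(1))^n$. The image of each of these points under $\rho$ specializes to a point of class $[z]$.
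\end{proof}

We also use the following standard facts of deformation theory \cite[Chap.~2 and \S3.3]{Sernesi}.

\smallskip

\nd (D1) The deformation functors of a projective variety $V$, and of a pair $(V,L)$ with $L$ a line bundle, have hulls. A formal deformation over a power series ring whose Kodaira--Spencer map is bijective is a hull.

\smallskip

\nd (D2) The space of first order deformations of $V$ is $H^1(V,T_V)$ if the local sheaf $\mathcal T^1_V$ has no nonzero global section. If $V$ has two smooth branches crossing normally along $D$, then $\mathcal T^1_V$ is the tensor product of the normal bundles of $D$ in the two branches \cite{Friedman}.

\smallskip

\nd (D3) Projective schemes over $k[[t]]$ with isomorphic formal completions are isomorphic \cite[5.4.1]{EGA}.

\section{Proof of Theorem~\ref{thm:main}}\label{sect:proof}

\begin{defn}
A projective variety $V$ of dimension $n$ over $\Omega$ is {\it tied to $\theta$} if there are a birational morphism $\nu:\widetilde V\to V$ from a projective variety and a morphism $\rho:\widetilde V\to C_\Omega$ such that, for every line bundle $L$ on $V$,
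$$
\rho_*\bigl(c_1(\nu^*L)^n\bigr)\in\Q\theta\quad\text{in }\Pic(C_\Omega)_\Q .
$$
\end{defn}

\begin{thm}\label{thm:criterion}
Let $V$ be a projective variety over $k$. Assume that the geometric generic fiber of every flat projective $k[[t]]$-scheme with special fiber $V$ is a variety tied to $\theta$. If $V$ is a closed fiber of a flat projective morphism to a variety, then no closed fiber of this morphism is a unirational variety.
\end{thm}
\begin{proof}
Suppose that $\cX\to B$ has closed fibers $\cX_b\cong V$ and $\cX_{b_0}$, the latter being a unirational variety. Two closed points of a variety lie in the image of a smooth connected affine curve. So we may assume that $B$ is such a curve and that $\cX\subset\PP^N_B$. Let $n$ and $d$ be the dimension and the degree of the fibers.

Completing at $b$, we obtain an algebraically closed field $\Omega\supset k(B)$ such that $\cX_\Omega$ is tied to $\theta$. Comparing degrees gives
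\begin{equation}\label{eq:dtheta}
\rho_*\bigl(c_1(\nu^*\cO(1))^n\bigr)=d\,\theta .
\end{equation}
The morphisms $\nu$ and $\rho$ are defined, and (\ref{eq:dtheta}) holds, over a finitely generated extension $K'$ of $k(B)$.

The valuation of $k(B)$ at $b_0$ extends to a discrete valuation of $K'$. Complete $K'$, choose a coefficient field containing $k$, and let $\kappa$ be its algebraic closure. This gives a $k$-embedding $K'\to\kappa((t))$ which induces a local homomorphism $\cO_{B,b_0}\to\kappa[[t]]$. The base change of $\cX$ to $\kappa[[t]]$ has a unirational special fiber. By Lemma~\ref{lem:sp} with $T=C_\kappa$, and by (\ref{eq:dtheta}), we have $d\,\theta=d\,[z]$ in $\Pic(C_\kappa)_\Q$ for some $z\in C(\kappa)$. This contradicts (A2).
\end{proof}

It remains to check the hypothesis for $V=X\times W$. We show first that the gluing controls the polarizations, and then that it controls the deformations.

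\begin{prop}\label{prop:tied}
Let $\lambda\in\Omega\setminus\{0,1\}$ satisfy $\Hom(\Jac\wC_\Omega,E_\lambda)=0$, and let $W'$ be a smooth projective variety of dimension $n-2$ over $\Omega$. Then $X_\lambda\times W'$ is tied to $\theta$.
\end{prop}
\begin{proof}
The hypothesis gives $\Pic(\wC\times E_\lambda)=\Pic(\wC_\Omega)\oplus\Pic(E_\lambda)$. Taking the invariants of $(\iota,-1)$, we get
$$
\Pic(Y_\lambda)_\Q=\pi^*\Pic(C_\Omega)_\Q\oplus\Q F.
$$
Let $L$ be a line bundle on $X_\lambda$, and write $\nu^*L=\pi^*M+eF$. Its restriction to every $Z_i$ has class $M$. Since it comes from $X_\lambda$, we have $M=\sigma_1^*M$ and $M=\sigma_2^*M$. By (\ref{eq:inv}),
\begin{equation}\label{eq:pic}
\nu^*L\in\Q\,\pi^*\theta\oplus\Q F.
\end{equation}
The squares of $\pi^*M$ and $F$ vanish, and $F$ has degree two on the fibers of $\pi$. Hence $\pi_*(c_1(\nu^*L)^2)=4eM\in\Q\theta$.

Now let $L$ be a line bundle on $X_\lambda\times W'$, and $\widetilde L$ its pullback to $Y_\lambda\times W'$. The hypothesis persists under extension of $\Omega$, so (\ref{eq:pic}) applies over every geometric point of $W'$. A class as in (\ref{eq:pic}) is determined by its intersection numbers. Hence the restrictions of $\widetilde L$ over the geometric generic point and over a fixed closed point of $W'$ differ by torsion. By the seesaw theorem, a power of $\widetilde L$ has the form $L_1\boxtimes L_2$, where $L_1$ comes from $X_\lambda$. The pushforward of $c_1(L_1\boxtimes L_2)^n$ to $C_\Omega$ is
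$$
\binom n2\deg\bigl(c_1(L_2)^{n-2}\bigr)\,\pi_*\bigl(c_1(L_1)^2\bigr)\in\Q\theta.\qedhere
$$
\end{proof}

\begin{lem}\label{lem:T1}
We have $H^1(C,T_C)^G=0$. Moreover, $H^0(X,\mathcal T^1_X)=0$, $H^0(X,T_X)=0$ and $\dim H^1(X,T_X)=1$.
\end{lem}
\begin{proof}
The space $H^1(C,T_C)^G$ is dual to $H^0(C,\omega_C^2)^G$. The latter consists of the quadratic differentials on $\PP^1$ with at most simple poles at three given points, so it is zero.

By (D2), $\mathcal T^1_X$ equals $\tau\otimes\sigma_i^*\tau$ on the $i$th component of $D$. This line bundle has degree zero, and is nontrivial by (A3). So it has no nonzero section.

A derivation of $k[[u,x,y]]/(xy)$ is a pair of vector fields on the two branches which are tangent to the double curve and agree on it. Hence there is an exact sequence
\begin{equation}\label{eq:TX}
0\to T_X\to\nu_*T_Y(-\log Z)\to T_D\to0,
\end{equation}
where the last map is the difference of the two restrictions. Put $E:=E_{\lambda_0}$. The splitting of the tangent bundle of $\wC\times E$ descends to
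$$
T_Y(-\log Z)=\pi^*T_C\oplus T_{Y/C}(-Z).
$$
We compute cohomology on $\wC\times E$ by the K\"unneth formula and take invariants. Neither $T_{\wC}$ nor $T_E(-E[2])$ has a nonzero section. So both summands have $H^0=0$, and
$$
H^1(Y,\pi^*T_C)=H^1(C,T_C),\qquad H^1(Y,T_{Y/C}(-Z))=H^1(E,T_E(-E[2]))^{\{\pm1\}}.
$$
The second space is dual to the space of even functions on $E$ with at most simple poles along $E[2]$. An even function has even order at each point of $E[2]$, so these functions are constant. The second space thus has dimension one.

Since $H^0(D,T_D)=0$, the sequence (\ref{eq:TX}) identifies $H^1(X,T_X)$ with the kernel of $H^1(Y,T_Y(-\log Z))\to H^1(D,T_D)$. This map is zero on the second summand. On the first it is $\xi\mapsto(\xi-\sigma_1^*\xi,\ \xi-\sigma_2^*\xi)$, whose kernel is $H^1(C,T_C)^G=0$.
\end{proof}

\begin{prop}\label{prop:def}
Let $\cX$ be a flat projective $k[[t]]$-scheme with special fiber $X\times W$. After replacing $t$ by a root, we have $\cX\cong X_\lambda\times_{k[[t]]}\mathcal W$, where $\lambda\in\lambda_0+tk[[t]]$ and $\mathcal W$ is a product of smooth projective curves over $k[[t]]$.
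\end{prop}
\begin{proof}
By Lemma~\ref{lem:T1} and (D2), the hull of $X$ has the form $k[[s]]/I$ with $I\subset(s^2)$. The family $X_{\lambda_0+\epsilon}$ over $k[[\epsilon]]$ is induced by a homomorphism $s\mapsto\phi(\epsilon)$.

We claim that $\phi\ne0$. Otherwise the family is trivial by (D3), so the geometric generic fiber of $Y_{\lambda_0+\epsilon}$ is isomorphic to the base change of $Y$. The smooth curves of genus one on these surfaces are the fibers of $\pi$, because $g\ge2$. Hence $E_{\lambda_0+\epsilon}$ and $E_{\lambda_0}$ have the same $j$-invariant, which is false. This proves the claim, and it follows that $I=0$.

Neither $X$ nor any factor of $W$ has a nonzero vector field, and $\mathcal T^1_{X\times W}$ is the pullback of $\mathcal T^1_X$. By (D2) and the K\"unneth formula, the space of first order deformations of $X\times W$ is the direct sum of those of its factors. All factors have smooth hulls, so the product of these hulls is a hull of $X\times W$ by (D1). Thus the completion of $\cX$ is a product of formal deformations of the factors.

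The deformations of the curves are algebraizable. The deformation of $X$ is induced by $s\mapsto\psi(t)$ for some $\psi\in tk[[t]]$. Write $\phi=u(\epsilon)^e$, where $u$ has order one. Since $\psi$ has an $e$th root in $k[[t^{1/e}]]$, the equation $\phi(\epsilon)=\psi(t)$ has a solution $\epsilon\in t^{1/e}k[[t^{1/e}]]$. Put $\lambda:=\lambda_0+\epsilon$, and apply (D3).
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
Let $\cX$ and $\lambda$ be as in Proposition~\ref{prop:def}, and let $\Omega$ be the algebraic closure of $k((t))$. A homomorphism $\Jac\wC_\Omega\to E_\lambda$ extends to the abelian schemes over $k[[t^{1/m}]]$ for some $m$, and it is determined by its reduction. So it is zero by (A4). By Proposition~\ref{prop:tied}, $\cX_\Omega$ is tied to $\theta$. The assertion now follows from Theorem~\ref{thm:criterion}, since toric varieties are rational.
\end{proof}

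\section{Examples and positive characteristic}\label{sect:ex}

We first show that non-normality is not essential. Instead of identifying points by $\sigma_1$ and $\sigma_2$, we blow up their graphs.

\begin{thm}\label{thm:normal}
There is a normal projective variety $X'$ of dimension seven, defined over $\Qb$ and smooth outside one point, for which the conclusion of Theorem~$\ref{thm:main}$ holds. In particular, $X'$ has no toric degeneration.
\end{thm}
\begin{proof}
{\it Step 1: a rigid fourfold.} Let $P_5$ be the blow-up of $\PP^2$ at four general points, and let $\ell_0,\ell_1,\ell_2$ be three of the exceptional curves. The groups $H^0(T_{P_5})$, $H^1(T_{P_5})$ and $H^1(\cO_{P_5})$ vanish. Put $\sigma_0:=\mathrm{id}$, and let $\Delta_i\subset C\times C$ be the graph of $\sigma_i$. Let $\mu:Y'\to P:=C\times C\times P_5$ be the blow-up along the three disjoint surfaces $\Sigma_i:=\Delta_i\times\ell_i$, with exceptional divisor $\mathrm{Ex}$.

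The normal bundle $N_i$ of $\Sigma_i\cong C\times\PP^1$ is the direct sum of the pullbacks of $T_C$ and $\cO(-1)$, so $H^0(N_i)=0$. We have $R\mu_*T_{Y'}=\ker(T_P\to\bigoplus N_i)$. Hence $H^1(T_{Y'})$ is the kernel of
$$
H^1(T_P)=H^1(T_C)^{2}\to\bigoplus_iH^1(N_i),\qquad(\xi,\xi')\mapsto(\sigma_i^*\xi'-\xi)_{i=0,1,2}.
$$
By Lemma~\ref{lem:T1}, we get $H^1(T_{Y'})=0$.

\smallskip

{\it Step 2: a polarization.} Let $A$ be a sufficiently ample line bundle on $P_5$. Put $H':=\omega_C\boxtimes\omega_C\boxtimes A$ and $M:=\mu^*H'(-\mathrm{Ex})$. Let $\rho:Y'\to C$ be the first projection. We claim the following.

\smallskip

\nd (1$^\circ$) $M$ is ample.

\nd (2$^\circ$) If $\eta\in H^1(\cO_{Y'})$ satisfies $\eta u=0$ in $H^1(M)$ for all $u\in H^0(M)$, then $\eta=0$.

\nd (3$^\circ$) $\rho_*(c_1(M)^4)\in\Q\theta$.

\smallskip

Let $F_1,F_2$ be fibers of the two projections of $C\times C$. The class $(g+1)(F_1+F_2)-\Delta_0$ is nef, because it is numerically the pullback of the theta divisor under the sum map to $\Jac C$. Since $2g-2>g+1$, the bundle $(\omega_C\boxtimes\omega_C)(-\Delta_i)$ is ample for $i=0$, and hence for all $i$. The ideal sheaf $\mathcal I$ of $\bigsqcup\Sigma_i$ is a quotient of
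$$
\cO(-\ell_0-\ell_1-\ell_2)\oplus\bigoplus_i\cO\Bigl(-\Delta_i-\sum_{j\ne i}\ell_j\Bigr),
$$
where the divisors are pulled back to $P$. So $\mathcal I\otimes H'$ is a quotient of a direct sum $\mathcal V$ of ample line bundles. Thus $Y'$ embeds in $\PP(\mathcal V)$ with $\cO(1)|_{Y'}=M$, proving (1$^\circ$).

For (2$^\circ$), write $\eta=(\eta_1,\eta_2)\in H^1(\cO_C)^2$. Take a nonzero $a\in H^0(A(-\ell_0-\ell_1-\ell_2))$ and $u_1,u_2\in H^0(\omega_C)$. Then $u:=u_1\boxtimes u_2\boxtimes a$ is a section of $M$. The image of $\eta u$ in $H^1(P,H')$ has K\"unneth components $(\eta_1u_1)\otimes u_2\otimes a$ and $u_1\otimes(\eta_2u_2)\otimes a$. If they always vanish, then $\eta=0$ by Serre duality.

For (3$^\circ$), note that $\mu_*(c_1(M)^4)$ is the sum of $c_1(H')^4$ and of classes on the $\Sigma_i$ which are polynomials in $c_1(H')$ and the Chern classes of $N_i$. Since $\sigma_i^*\omega_C\cong\omega_C$, each term pushes forward to a multiple of $\omega_C$. Now use (\ref{eq:inv}).

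\smallskip

{\it Step 3: the variety.} Put $\cE:=\cO x_0\oplus Mx_1\oplus Mx_2\oplus Mx_3$, where the $x_i$ label the summands. Let $p:\wX\to Y'$ be the projective bundle with $p_*\cO(1)=\cE$, and put
$$
X':=\Proj\bigoplus_{m\ge0}H^0(Y',\Sym^m\cE).
$$
This is the normal projective cone over $(Y'\times\PP^2,M\boxtimes\cO(1))$. The morphism $\wX\to X'$ contracts the section $x_1=x_2=x_3=0$ to the vertex, and is an isomorphism on the complement $U$. A line bundle on $\wX$ which is trivial on this section is a power of $\cO(1)$. So $\Pic X'$ is generated by $\cO(1)$, and the same holds over any $\Omega$. Since $p_*(c_1(\cO(1))^7)=15\,c_1(M)^4$, (3$^\circ$) shows that $X'_\Omega$ is tied to $\theta$.

\smallskip

{\it Step 4: rigidity.} Let $m\ge1$ satisfy $H^1(X',\cO(m))=0$. We show that every first order deformation of $(X',\cO(m))$ is trivial. Its restriction to $U$ is given by a class in $H^1(U,\mathcal D)$, where $\mathcal D$ is the Atiyah algebra of $\cO(m)$. In characteristic zero, $\mathcal D$ is also that of $\cO(1)$. Since $\wX\setminus U$ has codimension three, a vector bundle on $\wX$ has the same $H^1$ on $\wX$ and on $U$. The Euler sequence gives
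$$
0\to p^*\cE^\vee(1)\to\mathcal D\to p^*T_{Y'}\to0.
$$
By Step 1, our class therefore comes from some $\xi=(\xi_{ij})\in H^1(Y',\mathcal{E}nd\,\cE)$, where $\xi_{ij}$ is the component from the $i$th summand to the $j$th.

Every $s\in H^0(X',\cO(m))=H^0(Y',\Sym^m\cE)$ lifts to the deformation. Hence $\xi\cdot s=0$ in $H^1(Y',\Sym^m\cE)$, where $\xi$ acts as a derivation (cf.\ \cite[\S3.3]{Sernesi}). Taking $s=x_0^m$, we get $\xi_{0j}=0$ for all $j$. For $i\ge1$, we have $\xi_{i0}\in H^1(M^{-1})=0$ by Kodaira vanishing. Taking $s=ux_0^{m-1}x_i$ with $u\in H^0(M)$, we then get $\xi_{ij}u=0$ for $i,j\ge1$. So $\xi=0$ by (2$^\circ$), and the deformation of the pair is trivial over $U$. Since $X'$ is normal, the deformed structure sheaf and line bundle are the direct images of their restrictions to $U$. So the deformation is trivial.

By (D1) and (D3), every flat projective $k[[t]]$-scheme with special fiber $X'$ is now trivial: apply Step 4 to a high power of a relatively ample line bundle. By Step 3, Theorem~\ref{thm:criterion} applies.
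\end{proof}

Next we turn to smooth varieties, where we use Lemma~\ref{lem:sp} for the full Chow group.

\begin{thm}\label{thm:smooth}
A very general surface $V\subset\PP^3_\C$ of degree $e\ge7$ has no isotrivial toric degeneration. Hence $\Gamma(L,v)$ is not finitely generated for any ample $L$ on $V$ and any valuation $v$ with value group $\Z^2$.
\end{thm}
\begin{proof}
By the Noether--Lefschetz theorem, $\Pic V$ is generated by the hyperplane class $h$. By Roitman's theorem \cite{Roitman}, $\CH_0(V)$ is torsion free. By a theorem of Voisin \cite{Voisin}, no two distinct points of a very general surface of degree at least seven are rationally equivalent. We may also assume that the field $k_1$ generated by the ratios of the coefficients of $V$ is the function field over $\Q$ of the space of all surfaces of degree $e$.

Suppose that $V$ has an isotrivial toric degeneration. After a finite base change and completion, we obtain $\cX$ as in Lemma~\ref{lem:sp}, with $\kappa=\C$, $\cX_K\cong V_K$ and $\cO(1)=mh$ on $V_K$. With $T=V$, the lemma gives $m^2h^2=m^2e\,[z]$ for some point $z$. So $h^2=e\,[z]$, and by the above $z$ is the only point with this property. Hence $z$ is fixed by $\mathrm{Aut}(\C/k_1)$, and lies in $V(k_1)$.

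Thus the universal surface of degree $e$ has a rational section. But its total space is a projective bundle over $\PP^3$, so its Chow ring is generated by $h$ and the hyperplane class of the parameter space. Every cycle of codimension two therefore has degree divisible by $e$ on the generic fiber. This is a contradiction.
\end{proof}

Finally, we show that no counterexample exists in the remaining cases. The flag used in the proof is taken from \cite{AKL}.

\begin{thm}\label{thm:positive}
Let $V$ be a projective variety of dimension $n\ge1$ over an algebraically closed field $k$. If $n=1$ or $k$ has characteristic $p>0$, then $V$ has a toric degeneration.
\end{thm}
\begin{proof}
We use the fact that a submonoid of a lattice is finitely generated if its cone is spanned by finitely many of its elements \cite[Lem.~3.1]{Kuroda}. If $n=1$, take a smooth point $z$, $L=\cO(z)$ and the order of vanishing at $z$. Both extremal rays of the cone are attained, so Anderson's theorem applies.

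Next, let $k=\overline{\bf F}_p$, and let $L$ be very ample of degree $d$. By Bertini's theorem, there are $s_1,\ldots,s_{n-1}\in H^0(V,L)$ such that each scheme $V_i:=\{s_1=\cdots=s_i=0\}$ is a variety of dimension $n-i$. Let $z$ be a smooth point of the curve $V_{n-1}$, and let $s_0\in H^0(V,L)$ be nonzero at $z$. The group $\Pic^0(V_{n-1})$ is torsion. So, by Serre vanishing, there are $m\ge1$ and $s_n\in H^0(V,L^m)$ whose divisor on $V_{n-1}$ is $md\,z$.

Let $v$ be the valuation of the flag $V\supset V_1\supset\cdots\supset V_{n-1}\ni z$, with local equations $s_i/s_0$. For $0\ne s\in H^0(V,L^j)$, we compute $v(s/s_0^j)=(a_1,\ldots,a_n)$ by dividing by $s_1^{a_1}$, restricting to $V_1$, and so on. The process ends with a nonzero section of $L^{j-a_1-\cdots-a_{n-1}}$ on $V_{n-1}$ of order $a_n$ at $z$. Hence
$$
a_1,\ldots,a_n\ge0\quad\text{and}\quad a_1+\cdots+a_{n-1}+a_n/d\le j.
$$
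The cone defined by these inequalities is spanned by the elements of $\Gamma(L,v)$ given by $s_0,\ldots,s_n$. So Anderson's theorem applies again.

For general $k$ of characteristic $p$, write $V$ as the fiber over a dominant $k$-point of a flat projective family $\mathcal V\to B$, where $B$ is a variety over $\overline{\bf F}_p$ and the fibers are geometrically integral. Let $\cL$ be relatively very ample. Fix a closed point $b$, and let $\mathcal Y$ be the degeneration of $(\mathcal V_b,\cL_b)$ over the affine line constructed above. Shrink $B$ around $b$, and embed $\mathcal V$ and $\mathcal Y$ by the complete linear systems of a sufficiently divisible power of the polarization. Then both families map to the Hilbert scheme of the same $\PP^N$.

The closure $B'$ of the image of $\mathrm{PGL}_{N+1}\times B$ in this Hilbert scheme is irreducible. It contains the nonzero fibers of $\mathcal Y$, and hence also the toric fiber. Since $B'_k$ contains the point of $V$, the universal family over $B'_k$ is a toric degeneration of $V$.
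\end{proof}

\begin{rem}
In Theorems~\ref{thm:main} and \ref{thm:normal}, the singular points serve to restrict the polarizations. On a smooth variety mapping onto $C$, one can twist an ample line bundle by $\Pic^0(C)$ so that the class in (\ref{eq:dtheta}) becomes a multiple of a point. Thus Theorem~\ref{thm:criterion} never applies to a smooth variety, and that case needs a different obstruction.
\end{rem}

\end{document}
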